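\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\mf{\mathfrak}
\newcommand\mc{\mathcal}
\newcommand\mb{\mathbb}
\newcommand\mbf{\mathbf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Mat}{Mat}

\title[Vasconcelos' Conjecture on the Normal Module]{Logarithmic Forms and Vasconcelos' Conjecture on the Normal Module}
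\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given an ideal $I$ of finite projective dimension in a local ring $R$, Vasconcelos conjectured in 1985 that the normal module $\Hom_R(I,R/I)$ has finite projective dimension over $R/I$ only if $I$ is generated by a regular sequence. In this paper, we prove the conjecture for every ideal of every regular local ring containing $\mb{Q}$. The quotient is not assumed to be graded, reduced or Cohen--Macaulay. The proof rests on Steenbrink's vanishing theorem, which we apply to a canonical one-form with coefficients in the normal module.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main theorem}

Let $R$ be a Noetherian local ring, $I$ be a proper ideal of finite projective dimension, and $S:=R/I$. If $I$ is a complete intersection, then the conormal module $I/I^2$ is free over $S$, and so is the normal module
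$$N_I:=\Hom_R(I,R/I)=\Hom_S(I/I^2,S).$$
In the opposite direction, Vasconcelos
\begin{enumerate}
\item proved in \cite{V67}, as did Ferrand \cite{Fe}, that $I$ is a complete intersection if $I/I^2$ is free;
\item conjectured in \cite{V78} that $\pd_S(I/I^2)<\infty$ is already enough, which was proved by Avramov--Herzog \cite{AH} for graded algebras of characteristic zero and by Briggs \cite{Br} in general;
\item proposed in \cite{V85} the following statement for the normal module.
\end{enumerate}

\begin{conjecture}[{Vasconcelos \cite[p.~373]{V85}, see also \cite{DHM}}]
\label{conj}
If $\pd_S N_I<\infty$, then $I$ is a complete intersection.
\end{conjecture}

The principal case is that of a regular ring $R$, where $I$ is an arbitrary proper ideal. The earlier results known to us need additional hypotheses. For Cohen--Macaulay $S$, Dey--Holanda--Miranda-Neto \cite{DHM} proved the conjecture when $I/I^2$ is maximal Cohen--Macaulay, and when the module of differentials is almost Cohen--Macaulay. Further conditional cases are in \cite{DHM} and in Holanda--Miranda-Neto \cite{HM}. The theorem of Briggs applies whenever $I/I^2$ has a map to a module of finite projective dimension which is injective modulo the maximal ideal. A resolution of $N_I$ does not directly supply such a map, since a priori all homomorphisms $I/I^2\to S$ may take values in the maximal ideal.

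Our main result is the following.

\begin{theorem}[Theorem \ref{thm:general}]
\label{thm:main}
Let $R$ be a regular local ring containing $\mb{Q}$, and $I\subset R$ be a proper ideal. If $N_I$ has finite projective dimension over $R/I$, then $I$ is generated by a regular sequence.
\end{theorem}

Thus the conjecture holds for all algebraic, analytic and formal singularities of equal characteristic zero, embedded in a nonsingular space. In global terms, a closed subscheme of a regular Noetherian $\mb{Q}$-scheme is a local complete intersection exactly at the points where its normal sheaf is a perfect complex.

We explain the two halves of the proof in Sections \ref{intro2} and \ref{intro3}. The cases of Conjecture \ref{conj} which we do not settle are stated in Section \ref{intro5}.

\subsection{The derivative of the syzygy matrix}
\label{intro2}

Suppose that $R$ is the local ring of a smooth complex variety at a closed point $x$, with local coordinates $x_1,\dots,x_m$, and that $I$ defines a subscheme $X$. The derivation $\partial/\partial x_i$ induces an element $\bar\partial_i\in N_I$. We consider the one-form
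\begin{equation}
\label{eq:theta}
\theta:=\sum_{i=1}^m\bar\partial_i\otimes dx_i
\end{equation}
on $X$, with coefficients in $N_I$. It vanishes wherever $X$ is a local complete intersection, because there it is the map $f\mapsto df|_X$ on $I$.

Let $\psi$ be a minimal matrix of syzygies of $I$, and $J$ be the ideal generated by its entries. The lifting of syzygies to first order deformations gives an $R$-linear map from $N_I$ to matrices over $R/J$ which sends $\bar\partial_i$ to $\partial\psi/\partial x_i$ (Lemma \ref{lem:rho}). Hence, if $\theta$ pulls back to zero on a curve in $X$ through $x$ with parameter $t$, then along this curve
$$\frac{d\psi}{dt}\equiv0\pmod J.$$
In characteristic zero, differentiation lowers the order of vanishing, so $\psi$ has to vanish identically on the curve. If the curve passes through a sufficiently general point of a component of maximal dimension, and $X$ is a complete intersection there, then $I$ itself is a complete intersection.

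\subsection{Steenbrink's vanishing theorem and one-forms with coefficients}
\label{intro3}

The difficulty is to find such a curve. The pull-back of $N_I$ to a curve usually has torsion at the point over $x$, so the generic vanishing of $\theta$ is not sufficient. We prove the following theorem, in which $Z$ may have non-isolated singularities.

\begin{theorem}[Theorem \ref{thm:curve}]
\label{thm:introcurve}
Let $Z$ be a normal affine complex variety of dimension $n\geq1$, $z\in Z$ be a closed point, and $T\subsetneq Z$ be a closed subset. Let
$$G=\{G_p\to\cdots\to G_1\to G_0\},\qquad p\leq\max(n-2,0),$$
be a complex of finite free $\mc{O}_Z$-modules, and $M:=H_0(G)$. Assume that the differentials of $G$ vanish at $z$, and that over $Z-\{z\}$ the sheaf $M$ is locally free and is resolved by $G$. If a section $\theta$ of $M\otimes\Omega^1_Z$ vanishes at the generic point, then there is a morphism $\gamma:C\to Z$ from a smooth curve such that
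$$z\in\gamma(C),\qquad \gamma(C)\not\subset T,\qquad \gamma^*\theta=0\ \text{ in }\ \gamma^*M\otimes\Omega^1_C.$$
\end{theorem}

Steenbrink's vanishing theorem \cite{St} shows that $\theta$ becomes a boundary on a resolution of $Z$, if logarithmic poles are allowed. We then remove the poles by a residue computation on a surface through $z$.

The bound on $p$ is the one imposed by Steenbrink's theorem. It is automatic for a resolution of $N_I$, because $N_I$ is a second syzygy. For this reason Theorem \ref{thm:main} needs no assumption on depth or dimension.

\subsection{Relation with the Lipman--Zariski problem}

The combination of Steenbrink's theorem with residues is due to van Straten--Steenbrink \cite{vSS}. They used it to extend differential forms to a resolution of an isolated singularity, and deduced that such a singularity is smooth if it has dimension at least three and a free tangent sheaf. Flenner \cite{Fl} generalized this to varieties which are smooth in codimension two. Theorem \ref{thm:introcurve} adapts their method to coefficients in a complex. In our situation the tangent sheaf need not be free and the expected conclusion is not smoothness. The link with complete intersections is provided by the syzygy matrix.

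\subsection{Relation with other ambient rings}
\label{intro5}

Theorem \ref{thm:main} implies Conjecture \ref{conj} for some singular rings $R$, including the finite quotient singularities of characteristic zero (Corollary \ref{cor:quotient}). We do not prove the conjecture for an arbitrary singular $R$, since the form \eqref{eq:theta} requires coordinates. We do not prove it in positive or mixed characteristic either. Characteristic zero is used in the vanishing theorem, in the residue computation and in the differentiation of $\psi$.

\subsection{Organization}
In Section \ref{sec2}, we relate the normal module to the syzygy matrix. In Section \ref{sec3}, we collect two facts on logarithmic forms, and in Section \ref{sec4} we deduce Theorem \ref{thm:introcurve} from them. In Section \ref{sec5}, we prove Theorem \ref{thm:main} over $\mb{C}$ for a subscheme which is a local complete intersection away from one point. In Section \ref{sec6}, we reduce the general case to this one. The appendix recalls a duality statement for cohomology with supports.

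\subsection{Notations}

\subsubsection{Rings and ideals}
All rings are commutative and Noetherian. A proper ideal of a local ring is a \emph{complete intersection} if it is generated by a regular sequence. In this case every minimal system of generators is a regular sequence. This property is preserved and reflected by flat local homomorphisms. The formation of $N_I$ commutes with flat base change, and in particular with localization.

A derivation $\partial:A\to A$ induces an $A$-linear map $I\to A/I$ for every ideal $I\subset A$. We denote it by $\bar\partial\in N_I$.

\subsubsection{Presentations}
A \emph{presentation} of an ideal $I\subset A$ is an exact sequence
$$A^b\xrightarrow{\ \psi\ }A^a\xrightarrow{\ f\ }A$$
in which the image of $f$ is $I$. We regard $f=(f_1,\dots,f_a)$ as a row vector and $\psi$ as an $a\times b$ matrix, and write $J(\psi)$ for the ideal generated by the entries of $\psi$. If $A$ is local, we call the presentation \emph{minimal} when $J(\psi)$ is contained in the maximal ideal, that is, when $f_1,\dots,f_a$ generate $I$ minimally.

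\subsubsection{Varieties and forms}
Varieties, including curves and surfaces, are integral, separated and of finite type over $\mb{C}$. The sheaf of K\"ahler differentials of $Z$ is $\Omega_Z^1$. For a simple normal crossing divisor $D=\sum D_i$ on a smooth variety $Y$, we have the residue sequence
\begin{equation}
\label{eq:residue}
0\to\Omega_Y^1\to\Omega^1_Y(\log D)\to\bigoplus_i\mc{O}_{D_i}\to0.
\end{equation}
If $G$ is a complex of free $\mc{O}_Z$-modules and $\mc{F}$ is a sheaf on a variety over $Z$, then $G\otimes\mc{F}$ means the tensor product of $\mc{F}$ with the pull-back of $G$. In hypercohomology, $G_j$ is placed in degree $-j$.

\section{Normal Modules and Syzygy Matrices}
\label{sec2}

In this section, we establish the algebraic facts needed in the proof. A presentation $(f,\psi)$ of $I\subset A$ gives $I/I^2=\coker(\psi\otimes A/I)$. By dualizing we obtain the exact sequence
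\begin{equation}
\label{eq:dual}
0\to N_I\to(A/I)^a\xrightarrow{\ \psi^\vee\ }(A/I)^b.
\end{equation}

\subsection{The length of a resolution}

\begin{lemma}
\label{lem:length}
Let $I$ be a proper ideal of a regular local ring $R$, and $S:=R/I$. Assume that $\pd_SN_I<\infty$. Then
\begin{enumerate}
\item $\pd_SN_I\leq\max(\depth S-2,0)$;
\item if $\depth S=0$, then $I$ is a complete intersection.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose a minimal presentation and let $Q$ be the cokernel of $\psi^\vee$ in \eqref{eq:dual}. Then $Q$ has finite projective dimension over $S$, so $\pd_SQ\leq\depth S$ by the Auslander--Buchsbaum formula. As $N_I$ is a second syzygy of $Q$, we obtain (1).

If $\depth S=0$, then $Q$ is free. The surjection $S^b\to Q$ is an isomorphism modulo the maximal ideal, and hence is an isomorphism. Thus $\psi\otimes S=0$ and $I/I^2$ is free over $S$. Now (2) follows from the theorem of Ferrand \cite{Fe} and Vasconcelos \cite{V67} recalled in the introduction.
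\end{proof}

\begin{lemma}
\label{lem:generic}
Let $I$ be a proper ideal of a regular local ring $R$, with a minimal presentation $(f,\psi)$. Let $\mf{p}\supset I$ be a prime such that $\hgt\mf{p}=\hgt I$ and $I_{\mf{p}}$ is a complete intersection. If $J(\psi)\subset\mf{p}$, then $I$ is a complete intersection.
\end{lemma}

\begin{proof}
The presentation remains minimal over $R_{\mf{p}}$, so $a=\hgt I_{\mf{p}}=\hgt\mf{p}=\hgt I$. Since $R$ is Cohen--Macaulay, $f_1,\dots,f_a$ is a regular sequence.
\end{proof}

\subsection{First order deformations of syzygies}

The next lemma is the usual lifting of relations to a first order deformation. We record that the lift is unique modulo $J(\psi)$.

\begin{lemma}
\label{lem:rho}
Let $(f,\psi)$ be a presentation of an ideal $I\subset A$, and $J:=J(\psi)$. There is an $A$-linear map
$$\rho:N_I\to\Mat_{a\times b}(A/J)$$
such that $\rho(\bar\partial)$ is the class of $\partial(\psi)$ for every derivation $\partial:A\to A$.
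\end{lemma}

\begin{proof}
Given $\phi\in N_I$, we choose a row vector $g=(g_1,\dots,g_a)$ over $A$ such that $g_i$ lifts $\phi(f_i)$. As $f\psi=0$, the entries of $g\psi$ lie in $I$. Hence there is $h\in\Mat_{a\times b}(A)$ with
\begin{equation}
\label{eq:lift}
g\psi+fh=0.
\end{equation}
Let $(g',h')$ be another choice. Then $g'-g=fu$ for an $a\times a$ matrix $u$, so $f(u\psi+h'-h)=0$. By exactness of the presentation, $u\psi+h'-h=\psi w$ for a $b\times b$ matrix $w$. Thus $h'\equiv h$ modulo $J$, and we define $\rho(\phi)$ as the class of $h$. The map $\rho$ is $A$-linear because \eqref{eq:lift} is linear in $(g,h)$.

Differentiating $f\psi=0$ gives $\partial(f)\psi+f\partial(\psi)=0$. So for $\phi=\bar\partial$ we can take $g=\partial(f)$ and $h=\partial(\psi)$.
\end{proof}

\begin{proposition}
\label{prop:order}
Let $A$ be a $\mb{C}$-algebra such that $\Omega^1_{A/\mb{C}}$ is free with a basis $dx_1,\dots,dx_m$, and let $\partial_1,\dots,\partial_m$ be the dual derivations. Let $(f,\psi)$ be a presentation of $I\subset A$. Let $\gamma:A\to\mb{C}[[t]]$ be a $\mb{C}$-algebra homomorphism which maps $J(\psi)$ into $(t)$, and assume that
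\begin{equation}
\label{eq:velocity}
\sum_{i=1}^m\bar\partial_i\otimes\frac{d\gamma(x_i)}{dt}=0\quad\text{in }\ N_I\otimes_A\mb{C}[[t]].
\end{equation}
Then $\gamma(J(\psi))=0$.
\end{proposition}

\begin{proof}
Otherwise $\gamma(J(\psi))$ generates the ideal $(t^e)$ for an integer $e\geq1$, and some entry of $\gamma(\psi)$ has order exactly $e$. We apply $\rho\otimes\mb{C}[[t]]$ to \eqref{eq:velocity}. By the chain rule and Lemma \ref{lem:rho},
$$\frac{d\gamma(\psi)}{dt}=\sum_{i=1}^m\gamma(\partial_i\psi)\,\frac{d\gamma(x_i)}{dt}\equiv0\pmod{t^e}.$$
This is impossible, as the derivative of a series of order $e$ has order $e-1$.
\end{proof}

\begin{example}
Let $I$ be the ideal of maximal minors of a $3\times2$ matrix of indeterminates. By the Hilbert--Burch theorem, we can take this matrix as $\psi$. Along a line $\psi=t\psi_0$ with $\psi_0$ of rank one, the left side of \eqref{eq:velocity} vanishes after inverting $t$. It is nevertheless nonzero, since $\rho$ sends it to $\psi_0$.
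\end{example}

\section{Logarithmic Forms on Resolutions}
\label{sec3}

In this section, we recall Steenbrink's theorem and prove a lemma on residues.

\subsection{Steenbrink's vanishing theorem}

\begin{theorem}[{Steenbrink \cite[Theorem 2]{St}}]
\label{thm:steenbrink}
Let $\bar Z$ be a projective variety of dimension $n$, and $\bar\Sigma\subsetneq\bar Z$ be a closed subset with smooth complement. Let $\pi:\bar Y\to\bar Z$ be a projective morphism from a smooth variety, which is an isomorphism over $\bar Z-\bar\Sigma$, such that $\bar D:=\pi^{-1}(\bar\Sigma)_{\mathrm{red}}$ is a simple normal crossing divisor. Then
$$R^q\pi_*\big(\Omega^r_{\bar Y}(\log\bar D)(-\bar D)\big)=0\qquad\text{for }q+r>n.$$
\end{theorem}

\begin{corollary}
\label{cor:supports}
Let $Z$ be a normal affine variety of dimension $n\geq2$, $z\in Z$ be a closed point, and $\Sigma:=\Sing(Z)\cup\{z\}$. There is a projective morphism $\pi:Y\to Z$ from a smooth variety such that
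\begin{enumerate}
\item $\pi$ is an isomorphism over $Z-\Sigma$, and $D:=\pi^{-1}(\Sigma)_{\mathrm{red}}$ is a simple normal crossing divisor;
\item for $E:=\pi^{-1}(z)$ and $j\leq n-2$, we have $H^j_E(Y,\Omega^1_Y(\log D))=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
We choose a projective closure $\bar Z$ of $Z$ and put $\bar\Sigma:=\Sing(\bar Z)\cup\{z\}$. Resolution of singularities gives a morphism as in Theorem \ref{thm:steenbrink}. Its restriction over $Z$ satisfies (1). The wedge product induces an isomorphism
$$\Omega_Y^1(\log D)^\vee\otimes\omega_Y\cong\Omega_Y^{n-1}(\log D)(-D).$$
By Lemma \ref{lem:duality}, the group in (2) is the Matlis dual of the stalk at $z$ of
$$R^{n-j}\pi_*\big(\Omega_Y^{n-1}(\log D)(-D)\big).$$
This sheaf vanishes by Theorem \ref{thm:steenbrink}, since $(n-j)+(n-1)>n$ for $j\leq n-2$.
\end{proof}

\subsection{Residues on a surface}

The following lemma is a variant of the classical residue argument (compare \cite{vSS}), for forms which only agree after restriction to the divisor.

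\begin{lemma}
\label{lem:residue}
Let $Y$ be a smooth surface, and $E=\sum E_i$ be a simple normal crossing divisor whose components are projective curves with a nondegenerate intersection matrix. Let $\{U_\alpha\}$ be an open cover of $Y$, and $\eta_\alpha\in\Gamma(U_\alpha,\Omega^1_Y(\log E))$ be forms such that
$$\eta_\alpha-\eta_\beta\in\Gamma\big(U_\alpha\cap U_\beta,\ \Omega^1_Y(\log E)(-E)\big)$$
for all $\alpha,\beta$. Then each $\eta_\alpha$ is a regular one-form.
\end{lemma}

\begin{proof}
In local coordinates $u,v$, the sheaf $\Omega^1_Y(\log E)(-E)$ is generated by $du$ and $u\,dv$ where $E=\{u=0\}$, and by $v\,du$ and $u\,dv$ where $E=\{uv=0\}$. Hence the differences $\eta_\alpha-\eta_\beta$ are regular, and they pull back to zero on each $E_j$.

In particular, the residues of the $\eta_\alpha$ along $E_i$ glue to a regular function on $E_i$. This function is a constant $c_i$, as $E_i$ is projective. After refining the cover, we may assume that $E_i$ has an equation $t_{i\alpha}$ on $U_\alpha$. By \eqref{eq:residue}, the form
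$$\xi_\alpha:=\eta_\alpha-\sum_ic_i\,\frac{dt_{i\alpha}}{t_{i\alpha}}$$
is regular. On $E_j\cap U_\alpha\cap U_\beta$ we have
$$\xi_\beta|_{E_j}-\xi_\alpha|_{E_j}=\sum_ic_i\,d\log(t_{i\alpha}/t_{i\beta})|_{E_j}.$$
The cocycle $d\log(t_{i\alpha}/t_{i\beta})|_{E_j}$ represents the first Chern class of $\mc{O}_Y(E_i)|_{E_j}$ in $H^1(E_j,\Omega^1_{E_j})\cong\mb{C}$, which is the degree $E_i\cdot E_j$ up to a fixed nonzero factor. The left side is a coboundary, so
$$\sum_ic_i\,(E_i\cdot E_j)=0\qquad\text{for all }j.$$
Hence all $c_i$ vanish, and $\eta_\alpha=\xi_\alpha$ is regular.
\end{proof}

\section{One-forms with Coefficients in a Complex}
\label{sec4}

In this section, we fix a normal affine variety $Z$ of dimension $n\geq1$, a closed point $z\in Z$ and a closed subset $T\subsetneq Z$. We put $\Sigma:=\Sing(Z)\cup\{z\}$.

\begin{definition}
A complex $G=\{G_p\to\cdots\to G_0\}$ of finite free $\mc{O}_Z$-modules, with differential $d_G$, is \emph{centered at $z$} if
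\begin{enumerate}
\item the entries of $d_G$ vanish at $z$;
\item over $Z-\{z\}$, the sheaf $H_0(G)$ is locally free and $H_j(G)=0$ for $j>0$.
\end{enumerate}
\end{definition}

Condition (2) implies that the augmented complex $G\to H_0(G)$ is locally split exact over $Z-\{z\}$. It therefore stays exact after pull-back to any scheme over $Z-\{z\}$.

\begin{theorem}
\label{thm:curve}
Let $G=\{G_p\to\cdots\to G_0\}$ be centered at $z$, with $p\leq\max(n-2,0)$, and let $M:=H_0(G)$. Let $\theta\in\Gamma(Z,M\otimes\Omega_Z^1)$ vanish at the generic point. Then there are a smooth curve $C$, a closed point $o\in C$ and a morphism $\gamma:C\to Z$ such that $\gamma(o)=z$, $\gamma(C)\not\subset T$, and $\gamma^*\theta=0$ in $\Gamma(C,\gamma^*M\otimes\Omega^1_C)$.
\end{theorem}

We keep the hypotheses of this theorem until the end of the section. As $Z$ is affine, we can fix a lift $\tilde\theta\in\Gamma(Z,G_0\otimes\Omega^1_Z)$ of $\theta$. We use the same letter for its pull-backs.

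\subsection{Vanishing with logarithmic poles}

\begin{lemma}
\label{lem:log}
Assume that $n\geq2$, and let $\pi:Y\to Z$, $D$ and $E$ be as in Corollary \ref{cor:supports}. Then the class of $\tilde\theta$ in $\mb{H}^0(Y,G\otimes\Omega_Y^1(\log D))$ is zero.
\end{lemma}

\begin{proof}
Let $\mc{K}:=G\otimes\Omega^1_Y(\log D)$. We consider the exact sequence
$$\mb{H}^0_E(Y,\mc{K})\to\mb{H}^0(Y,\mc{K})\to\mb{H}^0(Y-E,\mc{K}).$$
Over $Y-E$, the complex $\mc{K}$ resolves the locally free sheaf $\pi^*M\otimes\Omega^1_Y(\log D)$. The last group is the space of sections of this sheaf, and the image of the class of $\tilde\theta$ is $\pi^*\theta$. This section vanishes at the generic point, and hence vanishes.

The first group is computed by the spectral sequence
$$H^q_E\big(Y,G_j\otimes\Omega^1_Y(\log D)\big)\ \Longrightarrow\ \mb{H}^{q-j}_E(Y,\mc{K}).$$
The terms of total degree zero have $q=j\leq p\leq n-2$. Since $G_j$ is free, they vanish by Corollary \ref{cor:supports}. Thus $\mb{H}^0_E(Y,\mc{K})=0$, and the lemma follows.
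\end{proof}

\subsection{Restriction to a surface}

\begin{lemma}
\label{lem:surface}
If $n\geq2$, there is a closed surface $Z'\subset Z$ through $z$ such that $Z'\cap\Sigma$ is finite and $Z'\not\subset T$.
\end{lemma}

\begin{proof}
For $k=n,n-1,\dots,2$, we construct a closed subvariety $Z_k$ of dimension $k$ through $z$ such that
$$\dim(Z_k\cap\Sigma)\leq k-2,\qquad\dim(Z_k\cap T)\leq k-1.$$
Since $Z$ is normal, we can take $Z_n=Z$. Suppose that $Z_k$ is given and $k\geq3$. By prime avoidance, there is a function $h$ with $h(z)=0$ which does not vanish identically on $Z_k$, nor on any positive-dimensional component of $Z_k\cap\Sigma$ or of $Z_k\cap T$. We let $Z_{k-1}$ be an irreducible component of $Z_k\cap\{h=0\}$ through $z$. Finally, we put $Z':=Z_2$.
\end{proof}

\begin{proposition}
\label{prop:smooth}
There is a morphism $g:Y'\to Z$ from a smooth variety of positive dimension such that $z\in g(Y')$, $g(Y')\not\subset T$, and $g^*\theta=0$ in $\Gamma(Y',g^*M\otimes\Omega^1_{Y'})$.
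\end{proposition}

\begin{proof}
If $p=0$, we take any resolution of singularities of $Z$. Then $g^*\theta$ is a section of a locally free sheaf which vanishes generically, so it is zero.

Now we assume that $p\geq1$, so that $n\geq3$. Let $\pi:Y\to Z$ and $D$ be as in Lemma \ref{lem:log}, and $Z'$ be as in Lemma \ref{lem:surface}. We replace $Z$ by an affine neighborhood of $z$ in which $Z'\cap\Sigma=\{z\}$, and $Y$ by its preimage. The conclusion of Lemma \ref{lem:log} is preserved by this restriction.

The closure of $\pi^{-1}(Z'-\{z\})$ in $Y$ is a surface which is projective and birational over $Z'$. Let $Y'$ be a resolution of this surface on which the reduced preimage $E'$ of $D$ is a simple normal crossing divisor, and let $g:Y'\to Z$ be the induced morphism. Then $g(Y')=Z'$. As $Z'\cap\Sigma=\{z\}$, the divisor $E'$ is the reduced fiber of $g$ over $z$. Its components are projective curves contracted by the birational morphism from $Y'$ to the normalization of $Z'$, so their intersection matrix is negative definite \cite{Mu}.

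Forms with logarithmic poles along $D$ pull back to forms with logarithmic poles along $E'$. Hence by Lemma \ref{lem:log}, the class of $\tilde\theta$ in
$$\mb{H}^0\big(Y',G\otimes\Omega^1_{Y'}(\log E')\big)$$
is zero. We compute this group by the total \v{C}ech complex of a finite affine open cover $\{U_\alpha\}$ of $Y'$, and choose a cochain of degree $-1$ whose coboundary is $\tilde\theta$. Up to sign, its first two components are sections
$$\eta_\alpha\in\Gamma\big(U_\alpha,G_1\otimes\Omega^1_{Y'}(\log E')\big),\qquad
\eta_{\alpha\beta}\in\Gamma\big(U_\alpha\cap U_\beta,G_2\otimes\Omega^1_{Y'}(\log E')\big),$$
where $G_2=0$ if $p=1$, which satisfy
\begin{equation}
\label{eq:cech}
d_G\eta_\alpha=\tilde\theta|_{U_\alpha},\qquad\eta_\alpha-\eta_\beta=d_G\eta_{\alpha\beta}.
\end{equation}

The entries of $d_G$ vanish at $z$, so their pull-backs are sections of $\mc{O}_{Y'}(-E')$. By the second equation of \eqref{eq:cech}, the difference $\eta_\alpha-\eta_\beta$ is a section of $G_1\otimes\Omega^1_{Y'}(\log E')(-E')$. We fix a basis of $G_1$ and apply Lemma \ref{lem:residue} to each coordinate. It shows that
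$$\eta_\alpha\in\Gamma(U_\alpha,G_1\otimes\Omega^1_{Y'}).$$
By the first equation of \eqref{eq:cech}, the section $\tilde\theta$ lies locally in the image of $G_1\otimes\Omega^1_{Y'}\to G_0\otimes\Omega^1_{Y'}$. The cokernel of this map is $g^*M\otimes\Omega^1_{Y'}$, so $g^*\theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
Let $g:Y'\to Z$ be given by Proposition \ref{prop:smooth}, and $y\in Y'$ be a closed point over $z$. We choose a curve in $Y'$ through $y$ which is not contained in the proper closed subset $g^{-1}(T)$. Its normalization $C$, with a point $o$ over $y$, has the required properties.
\end{proof}

\section{Isolated Non-Complete Intersection Points}
\label{sec5}

In this section, we combine Proposition \ref{prop:order} with Theorem \ref{thm:curve}.

\begin{theorem}
\label{thm:isolated}
Let $A$ be a smooth $\mb{C}$-algebra, $\mf{m}$ be a maximal ideal, and $I\subset\mf{m}$ be an ideal. Assume that
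\begin{enumerate}
\item $(N_I)_{\mf{m}}$ has finite projective dimension over $(A/I)_{\mf{m}}$;
\item $I_{\mf{p}}$ is a complete intersection for every prime $\mf{p}$ with $I\subset\mf{p}\subsetneq\mf{m}$.
\end{enumerate}
Then $I_{\mf{m}}$ is a complete intersection.
\end{theorem}

\begin{proof}
Let $X:=\Spec A/I$, let $x\in X$ be the point given by $\mf{m}$, and put $n:=\dim\mc{O}_{X,x}$. By Lemma \ref{lem:length}(2), we may assume that $n\geq1$. After replacing $\Spec A$ by an affine neighborhood of $x$, we may assume the following.
\begin{enumerate}
\item[(a)] The module $\Omega^1_{A/\mb{C}}$ has a basis $dx_1,\dots,dx_m$, with dual derivations $\partial_1,\dots,\partial_m$.
\item[(b)] The ideal $I$ has a presentation $(f,\psi)$ with $J:=J(\psi)\subset\mf{m}$.
\item[(c)] The module $N_I$ has a resolution $G$ by finite free $A/I$-modules, of length at most $\max(n-2,0)$, whose differentials vanish at $x$.
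\item[(d)] The module $N_I$ is locally free on $X-\{x\}$.
\end{enumerate}
For (c), we spread out a minimal resolution over $\mc{O}_{X,x}$ and use Lemma \ref{lem:length}(1). For (d), the locus where $N_I$ is not locally free is closed, and by assumption (2) it contains no proper generization of $x$.

We choose a minimal prime $\mf{p}$ of $I$ with $\mf{p}\subset\mf{m}$ and $\dim A/\mf{p}=n$. Then $\hgt\mf{p}=\hgt I_{\mf{m}}$, and $I_{\mf{p}}$ is a complete intersection since $n\geq1$. By Lemma \ref{lem:generic}, it is enough to prove that $J\subset\mf{p}$. Suppose that $J\not\subset\mf{p}$.

Let $Z$ be an affine open subset of the normalization of $\Spec A/\mf{p}$ which contains exactly one point $z$ over $x$, and let $\nu:Z\to X$ be the natural morphism. The zero locus $T$ of $J$ in $Z$ is a proper closed subset. By (d), the resolution $G$ is locally split over $X-\{x\}$. Together with (c), this shows that $\nu^*G$ is centered at $z$. We have $H_0(\nu^*G)=\nu^*N_I$, and we consider
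$$\theta:=\sum_{i=1}^m\bar\partial_i\otimes d(\nu^*x_i)\in\Gamma(Z,\nu^*N_I\otimes\Omega^1_Z).$$

Let $K$ be the function field of $Z$, which is the residue field of $\mf{p}$. As $(I/I^2)_{\mf{p}}$ is free over $(A/I)_{\mf{p}}$, the natural map
$$N_I\otimes_A\Omega^1_{K/\mb{C}}\to\Hom_A(I,\Omega^1_{K/\mb{C}})$$
is an isomorphism. It sends $\theta$ to the homomorphism
$$h\mapsto\sum_{i=1}^m\nu^*(\partial_ih)\,d(\nu^*x_i)=d(\nu^*h),$$
which is zero because $\nu^*h=0$ for $h\in I$. Hence $\theta$ vanishes at the generic point.

By Theorem \ref{thm:curve}, there is a morphism from a smooth pointed curve $(C,o)$ to $(Z,z)$, with image not contained in $T$, along which $\theta$ pulls back to zero. We identify $\widehat{\mc{O}}_{C,o}$ with $\mb{C}[[t]]$ by a uniformizer $t\in\mc{O}_{C,o}$, and obtain a homomorphism $\gamma:A\to\mb{C}[[t]]$. It maps $J\subset\mf{m}$ into $(t)$. Moreover $\gamma(J)\neq0$, as the image of $C$ is not contained in $T$. The vanishing of the pull-back of $\theta$ gives \eqref{eq:velocity}. This contradicts Proposition \ref{prop:order}.
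\end{proof}

\section{Regular Local Rings of Characteristic Zero}
\label{sec6}

In this section, we deduce Theorem \ref{thm:main} from Theorem \ref{thm:isolated}.

\subsection{Smooth algebras over $\mb{Q}$}

\begin{proposition}
\label{prop:finite}
Theorem \ref{thm:main} holds when $R=B_{\mf{q}}$, where $B$ is a smooth $\mb{Q}$-algebra and $\mf{q}$ is a prime ideal.
\end{proposition}

\begin{proof}
Let $I\subset\mf{q}$ be an ideal of $B$ such that $(N_I)_{\mf{q}}$ has finite projective dimension over $(B/I)_{\mf{q}}$, and suppose that $I_{\mf{q}}$ is not a complete intersection. The hypothesis on $N_I$ passes to smaller primes containing $I$. So we may assume that $I_{\mf{p}}$ is a complete intersection for all primes $I\subset\mf{p}\subsetneq\mf{q}$.

We choose $t_1,\dots,t_s\in B$ whose images form a transcendence basis of the residue field of $\mf{q}$ over $\mb{Q}$, and put
$$L:=\mb{Q}(t_1,\dots,t_s),\qquad B_L:=B\otimes_{\mb{Q}[t_1,\dots,t_s]}L.$$
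Then $B_L$ is a localization of $B$, and $\mf{q}B_L$ is a maximal ideal with local ring $B_{\mf{q}}$. The ring $B_L$ is regular and of finite type over the perfect field $L$, so it is smooth over $L$. We fix an embedding $L\subset\mb{C}$, put $A:=B_L\otimes_L\mb{C}$, and choose a maximal ideal $\mf{m}\subset A$ over $\mf{q}B_L$.

The homomorphism $B_{\mf{q}}\to A_{\mf{m}}$ is flat and local, and its closed fiber has dimension zero. In particular, each prime strictly contained in $\mf{m}$ contracts to a prime strictly contained in $\mf{q}$. By flatness, $IA$ satisfies both assumptions of Theorem \ref{thm:isolated}. Hence $IA_{\mf{m}}$ is a complete intersection, and so is $I_{\mf{q}}$. This is a contradiction.
\end{proof}

\subsection{Descent of resolutions}

The normal module does not commute with arbitrary base change, so we keep track of it through complexes.

\begin{definition}
A \emph{normal pair} $(F,P)$ over a ring $A$ consists of a complex of finite free $A$-modules
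$$F=\{F_s\to\cdots\to F_2\xrightarrow{\ \psi\ }F_1\xrightarrow{\ f\ }F_0=A\}$$
and, for $I:=f(F_1)$, a complex of finite free $A/I$-modules of the form
$$P=\{G_p\to\cdots\to G_0\to F_1^\vee\otimes A/I\xrightarrow{\ \psi^\vee\ }F_2^\vee\otimes A/I\},$$
whose last term is in homological degree zero. We call $I$ the ideal of the pair. The pair is \emph{acyclic} if $H_i(F)=H_i(P)=0$ for all $i>0$.
\end{definition}

A homomorphism $A\to R$ carries a normal pair with ideal $I$ to a normal pair with ideal $IR$. By \eqref{eq:dual}, a proper ideal $I$ of a local ring $A$ is the ideal of an acyclic normal pair if and only if both $\pd_AI$ and $\pd_{A/I}N_I$ are finite.

\begin{lemma}
\label{lem:descent}
Let $A\to R$ be a local homomorphism of regular local rings. Let $(F,P)$ be a normal pair over $A$ with a proper ideal $I$, and assume that its base change to $R$ is acyclic. Then
\begin{enumerate}
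\item $(F,P)$ is acyclic;
\item if $I$ is a complete intersection, then so is $IR$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Avramov--Foxby--Herzog \cite[Theorem 1.1]{AFH}, the map $A\to\widehat R$ factors as $A\to A'\to\widehat R$, where the first map is flat and local with a regular closed fiber, and the second is surjective. Then $A'$ is regular, and the kernel of $A'\to\widehat R$ is generated by part of a regular system of parameters. Acyclicity is preserved and reflected by faithfully flat base change. Hence, by induction, it suffices to prove (1) when $R=A/(y)$ for a nonzero element $y$ of the maximal ideal.

Let $W$ be a complex of finite $A$-modules on whose terms $y$ acts injectively. If $H_i(W/yW)=0$, the long exact sequence shows that $y$ is surjective on $H_i(W)$ and injective on $H_{i-1}(W)$. In particular $H_i(W)=0$ by Nakayama's lemma. For $W=F$, we find that $F$ is acyclic and that $y$ is injective on $H_0(F)=A/I$. Thus $y$ is injective on the terms of $P$, and the same argument applies to $W=P$. This proves (1).

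For (2), we return to the given homomorphism $A\to R$. The Koszul complex of a regular sequence generating $I$ is homotopy equivalent to $F$ by (1). Its base change to $R$ is therefore acyclic, so the sequence stays regular in $R$.
\end{proof}

\begin{theorem}
\label{thm:general}
Let $R$ be a regular local ring containing $\mb{Q}$, and $I$ be a proper ideal with $\pd_{R/I}N_I<\infty$. Then $I$ is a complete intersection.
\end{theorem}

\begin{proof}
We choose an acyclic normal pair over $R$ with ideal $I$. The homomorphism $\mb{Q}\to R$ is regular, so by Popescu's theorem \cite{Po} the ring $R$ is a filtered colimit of smooth $\mb{Q}$-algebras.

The pair is described by finitely many elements of $R$ subject to finitely many polynomial equations. Indeed, we take the matrices of $F$, lifts to $R$ of the remaining matrices of $P$, and coefficients which express the entries of the consecutive products in $P$ as combinations of the entries of $f$. Hence the pair is the base change of a normal pair over a smooth $\mb{Q}$-algebra $B$, along a homomorphism $B\to R$.

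Let $\mf{q}\subset B$ be the preimage of the maximal ideal, $A:=B_{\mf{q}}$, and $I_A$ be the ideal of the induced pair over $A$. Then $I_AR=I$, so $I_A$ is proper. By Lemma \ref{lem:descent}(1), the module $N_{I_A}$ has finite projective dimension over $A/I_A$. By Proposition \ref{prop:finite}, the ideal $I_A$ is a complete intersection. So is $I$, by Lemma \ref{lem:descent}(2).
\end{proof}

\subsection{Quotient singularities}

\begin{corollary}
\label{cor:quotient}
Let $R\to R'$ be a local homomorphism with the going-down property, where $R'$ is a regular local ring containing $\mb{Q}$. Then Conjecture \ref{conj} holds for $R$. In particular, it holds for the ring of invariants of a finite group acting on $R'$.
\end{corollary}

\begin{proof}
Let $(F,P)$ be an acyclic normal pair over $R$ with a proper ideal $I$, where $F$ is the minimal resolution of $S:=R/I$. Put $S':=R'/IR'$. For a prime $\mf{q}\subset R'$ over $\mf{p}\subset R$, going-down gives
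$$\depth R'_{\mf{q}}=\hgt\mf{q}\geq\hgt\mf{p}\geq\depth R_{\mf{p}}.$$

We use the acyclicity lemma of Peskine--Szpiro \cite{PS}: a complex of finite free modules over a local ring is acyclic if its length is at most the depth of the ring and its homology in positive degrees has finite length. Suppose that $F\otimes R'$ is not acyclic, and let $\mf{q}$ be minimal in the support of its homology in positive degrees. The complex $F_{\mf{p}}$ is homotopy equivalent to a free complex of length at most $\depth R_{\mf{p}}$, so the lemma over $R'_{\mf{q}}$ gives a contradiction. Hence $F\otimes R'$ resolves $S'$.

For each $\mf{q}\supset IR'$ we now have $\pd_{R'_{\mf{q}}}S'_{\mf{q}}=\pd_{R_{\mf{p}}}S_{\mf{p}}$, and thus $\depth S'_{\mf{q}}\geq\depth S_{\mf{p}}$. The same argument over $S$ and $S'$ shows that $P\otimes R'$ is acyclic. By Theorem \ref{thm:general}, the ideal $IR'$ is a complete intersection.

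We choose a map from the Koszul complex of $f$ to $F$ which lifts the identity of $S$. Over $R'$ it becomes a comparison map between two minimal resolutions of $S'$, so it is an isomorphism. As $R\to R'$ is local, it is already an isomorphism over $R$. Thus the entries of $f$ form a regular sequence.
\end{proof}

\appendix

\section{Duality for Cohomology with Supports}

We recall the standard form of duality used in Corollary \ref{cor:supports}.

\begin{lemma}
\label{lem:duality}
Let $\pi:Y\to Z$ be a projective morphism of varieties, where $Y$ is smooth of dimension $n$. Let $z\in Z$ be a closed point, $E:=\pi^{-1}(z)$, and $\mb{E}$ be the injective hull of the residue field of $\mc{O}_{Z,z}$. For a locally free sheaf $\mc{F}$ of finite rank on $Y$, we have
$$H^j_E(Y,\mc{F})\cong\Hom_{\mc{O}_{Z,z}}\big(R^{n-j}\pi_*(\mc{F}^\vee\otimes\omega_Y)_z,\ \mb{E}\big).$$
\end{lemma}

\begin{proof}
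Let $\omega_Z^\bullet$ be the dualizing complex of $Z$ over $\mb{C}$. Local duality \cite[Chapter V]{Ha} gives
$$\mbf{R}\Gamma_E(Y,\mc{F})\cong\mbf{R}\Gamma_{\{z\}}(Z,\mbf{R}\pi_*\mc{F})
\cong\Hom_{\mc{O}_{Z,z}}\big(\mbf{R}\mc{H}om(\mbf{R}\pi_*\mc{F},\omega_Z^\bullet)_z,\ \mb{E}\big).$$
Grothendieck duality \cite[Chapter VII]{Ha} gives
$$\mbf{R}\mc{H}om(\mbf{R}\pi_*\mc{F},\omega_Z^\bullet)\cong\mbf{R}\pi_*(\mc{F}^\vee\otimes\omega_Y)[n].$$
The lemma follows by taking the cohomology in degree $j$.
\end{proof}

\end{document}
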